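\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\hS}{\widehat{\mathcal{S}}}
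\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fri}{\mathfrak{i}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title{Skein modules and the Habiro ring of a number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a canonical map from the Kauffman bracket skein module of any closed hyperbolic 3-manifold to an invertible module over the Habiro ring of its trace field. Its values at the roots of unity of odd order are the geometric Kauffman brackets. The construction applies to every isolated irreducible character of a closed 3-manifold. It gives perturbative link invariants which have integral coefficients and converge $p$-adically to the geometric brackets. We also prove that the skein module of an irreducible non-Haken manifold is finitely generated after completion at these roots of unity.
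\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The Kauffman bracket skein module $\cS(M)$ of an oriented 3-manifold is a $q$-deformation of the ring of $\SL_{2}$-characters of $\pi_{1}(M)$ (\cite{Bul97, PS00}). A principal aim of skein theory is to quantize hyperbolic geometry in this way. When $M$ is a thickened surface, the deformation is flat and can be described by generators and relations (\cite{ACDHM21, Che24}). For instance, Azad, Chen, Dreyer, Horowitz, and Moon present the Roger-Yang skein algebra of a punctured sphere by solving a commutative problem at $q = 1$ and lifting the answer to all $q$. The lifting depends on the freeness of the skein algebra.

For a general 3-manifold there is no such freeness (see \cite{BLP26} for a recent computation), and the connection with hyperbolic geometry is known one root of unity at a time. Let $M$ be closed and let $\zeta$ be a root of unity of odd order. The character ring acts on the specialization $\cS_{\zeta}(M)$ (\cite{BW16, Le15}). Frohman, Kania-Bartoszy\'nska, and L\^e proved that the fiber at an irreducible character $\chi$ is a line (\cite{FKL25}). The class of a link in this line is its \emph{geometric Kauffman bracket}. The construction gives no relation between the brackets at different roots of unity.

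For the trivial character, relations of this kind are central to quantum topology. The Witten-Reshetikhin-Turaev invariants of an integral homology sphere determine a power series (\cite{Oht96}). It has integer coefficients and converges $p$-adically to those invariants, as conjectured by Lawrence (\cite{Law95, Roz98}). Habiro showed that all of them come from one element of a completion of $\ZZ[q]$ (\cite{Hab08}), and Garoufalidis and L\^e extended this element to a map on the skein module (\cite{GL23}).

For the character of a hyperbolic structure, the expected target is the \emph{Habiro ring of the trace field}, introduced by Garoufalidis, Scholze, Wheeler, and Zagier (\cite{GSWZ24}). In this ring, the expansions at different roots of unity agree only after a Frobenius twist. The examples in \cite{GSWZ24} come from the series of \cite{DG18}, which are built from an ideal triangulation of a cusped manifold. The topological invariance of these series at $q = 1$ was proved in \cite{GSW23}, and links can be inserted by the quantum trace maps of \cite{GY24, PP24}. One closed manifold was studied in detail in \cite{Whe23}.

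Our main result is an analogue of the theorems of Habiro and Garoufalidis-L\^e for all closed hyperbolic 3-manifolds. More generally, let $\chi$ be an irreducible character which is an isolated point of the character scheme, of multiplicity $\mu$. The character of a closed hyperbolic structure has $\mu = 1$. Let $K$ be the trace field of $\chi$, and let $R = \cO_{K}[1/\Delta]$ for a sufficiently divisible integer $\Delta$ (Definition \ref{def:admissible}). We write $\Phi_{m}$ for the $m$-th cyclotomic polynomial and $\Lambda_{m}$ for the $\Phi_{m}$-adic completion of $R[q]$. Let $\cH_{R} \subset \prod_{m \text{ odd}}\Lambda_{m}$ be the Habiro ring of $R$ at the roots of unity of odd order (Definition \ref{def:Habiro}).

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:mainintro}
There are a projective $\cH_{R}$-module $\cL$ of rank $\mu$ and a $\ZZ[q^{\pm 1}]$-linear map $Z : \cS(M) \to \cL$ with the following properties for every odd $m$.
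\begin{enumerate}
\item For every homomorphism $\sigma : R[q]/(\Phi_{m}) \to \CC$, the map $Z$ identifies $\cL \otimes_{\sigma} \CC$ with the localization of $\cS_{\sigma(q)}(M)$ at the conjugate character $\sigma\chi$.
\item The image of $Z$ generates $\cL \otimes \Lambda_{m}$ outside finitely many maximal ideals.
\end{enumerate}
The pair $(\cL, Z)$ is unique up to a unique isomorphism. In particular, it is a topological invariant of $(M, \chi)$.
\end{theorem}

When $\mu = 1$, the theorem says that the geometric brackets of a link $L$ at all roots of unity of odd order are the values of the single element $Z(L)$. Expanding it at $q = 1$, we obtain a counterpart of Lawrence's conjecture. Here $\varphi_{p}$ is the Frobenius automorphism of the $p$-adic completion $R_{p}$.

\begin{corollary}\label{cor:padic}
Suppose that $\mu = 1$. Then $\langle L \rangle := Z(L)/Z(\emptyset)$ is a well-defined element of $R[[q-1]]$ with constant term $\chi(L)$. Let $p \nmid \Delta$ be a prime and let $n = p^{k}$. The geometric bracket of the empty link is nonzero at every primitive $n$-th root of unity. The geometric bracket $\langle L \rangle_{n} \in K[q]/(\Phi_{n})$, normalized by $\langle \emptyset \rangle_{n} = 1$, is $p$-integral, and
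\[
	\langle L \rangle = \varphi_{p}^{k}\left(\langle L \rangle_{n}\right) \quad \text{in } R_{p}[q]/(\Phi_{n}).
\]
\end{corollary}

The theorem also bounds the dimension of the generic skein module, which is finite by \cite{GJS23}. Bounds of this type were obtained in \cite{DKS25, FFK24} under global finiteness hypotheses on $M$. We need no such hypothesis.

\begin{corollary}\label{cor:dimension}
For any closed oriented $M$, the dimension of $\cS(M) \otimes \QQ(q)$ is at least the number of isolated irreducible characters, counted with multiplicity. If $M$ is hyperbolic, it is at least the degree of the trace field.
\end{corollary}

Our second result concerns generators. Detcherry, Kalfagianni, and Sikora conjectured that the skein module of a closed irreducible non-Haken manifold is finitely generated (\cite{DKS25}). We prove this after completion.

\begin{theorem}[Theorem \ref{thm:generators} and Corollary \ref{cor:nonHaken}]\label{thm:generatorsintro}
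Let $M$ be closed, irreducible, and non-Haken. There is a finite set of links which generates $\cS(M)/f\cS(M)$ for every product $f$ of cyclotomic polynomials of odd index. Thus $\varprojlim_{f} \cS(M)/f\cS(M)$ is a finitely generated module over $\varprojlim_{f}\ZZ[q]/(f)$.
\end{theorem}

To prove Theorem \ref{thm:mainintro}, we complete $\cS(M)$ along $\Phi_{m}$ and $\chi$, using the skein algebra of a punctured Heegaard surface. The result is a finitely generated $\Lambda_{m}$-module $\hS_{m}$ (Section \ref{sec:completion}). The congruence $T_{p}(x) \equiv x^{p} \bmod p$ for Chebyshev polynomials shows that $\hS_{m}$ and $\hS_{pm}$ have the same $p$-adic completion, up to $\varphi_{p}$ (Section \ref{sec:relations}). So the Frobenius twist of \cite{GSWZ24} has a skein theoretic origin.

The remaining difficulty is the lack of freeness: $\hS_{m}$ might be a torsion module. We exclude this by dimension theory. The $p$-adic completion of $\hS_{m}$ is a coherent sheaf on a two-dimensional regular scheme. It has rank $\mu$ along each of the infinitely many curves $\Phi_{p^{k}m} = 0$, so its generic rank is $\mu$.

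\begin{remark}
The last argument is modeled on the use of arithmetic points in Hida theory (\cite{Hid86}). The idea of studying $\cS(M)$ through infinitely many roots of unity appears in \cite{DKS25}. Over $\CC[[q-1]]$, localization at a character can also be approached by deformation quantization (\cite{GS23}). The new points here are integrality and the passage between roots of unity.
\end{remark}

\begin{remark}
We indicate what is not proved. In \cite{GSWZ24}, an invertible module over the Habiro ring is attached to each element of $K_{3}(K)$. For hyperbolic $M$ we expect $\cL$ to be closely related to the module of the Bloch invariant, but we do not compare the two. We do not treat roots of unity of even order, and Theorem \ref{thm:generatorsintro} does not settle the finite generation of $\cS(M)$ itself.
\end{remark}


\section{The Kauffman bracket skein module}\label{sec:skein}

In this section, we fix notation and collect the known results that we need. Throughout the paper, $M$ is a closed connected oriented 3-manifold, and $m$ is an odd positive integer.

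\begin{definition}
The \emph{skein module} $\cS(Y)$ of an oriented 3-manifold $Y$ is the $\ZZ[q^{\pm 1}]$-module spanned by isotopy classes of framed links in $Y$, including the empty link, modulo the relations
\[
	L_{\times} = AL_{0} + A^{-1}L_{\infty}, \qquad L \sqcup \bigcirc = (-A^{2} - A^{-2})L, \qquad \text{where } A = -q.
\]
Here $L_{0}$ and $L_{\infty}$ are the two smoothings of a crossing of $L_{\times}$. For a nonzero element $\xi$ of a field $\kk$, let $\cS_{\xi}(Y)$ be the $\kk$-vector space obtained by setting $q = \xi$.
\end{definition}

The sign is chosen so that $q = 1$ is the classical limit. The group $\cC(Y) := \cS(Y)/(q-1)$ is a commutative ring under disjoint union, and $\cC(Y) \otimes \CC$ is the coordinate ring of the $\SL_{2}(\CC)$-character scheme of $Y$ (\cite{Bul97, PS00}). A representation $\rho$ corresponds to the homomorphism $\chi : \cC(Y) \to \CC$ with $\chi(\gamma) = -\tr \rho(\gamma)$ for every knot $\gamma$. We call $\chi$ a \emph{character}. Its values generate its \emph{trace field} $K$. If $\chi$ is an isolated point, then $K$ is a number field, and the dimension of the local ring at $\chi$ is the \emph{multiplicity} of $\chi$.

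\begin{example}
If $\rho$ is irreducible, the tangent space at $\chi$ is $H^{1}(M; \mathrm{Ad}\,\rho)$ (\cite{Sik12}). This group vanishes if $\rho$ lifts the holonomy of a hyperbolic structure on $M$ (\cite{Wei62}). Then $\chi$ is isolated and has multiplicity one.
\end{example}

Choose a Heegaard splitting $M = Y_{1} \cup Y_{2}$ of genus $g \ge 2$. Let $\Sigma$ be the Heegaard surface with one point removed. Let $\cA := \cS(\Sigma \times [0,1])$ be its skein algebra, and let $\cC(\Sigma) := \cA/(q-1)$. The modules $\cA$, $\cS(Y_{1})$, and $\cS(Y_{2})$ are free over $\ZZ[q^{\pm 1}]$. The natural maps $\cA \to \cS(Y_{j})$ are surjective, and their kernels are a right ideal $I_{1}$ and a left ideal $I_{2}$. The handle slide lemma (\cite[Proposition 2.2]{Prz99}) gives
\begin{equation}\label{eqn:Heegaard}
	\cS(M) = \cA/(I_{1} + I_{2}) = \cS(Y_{1}) \otimes_{\cA} \cS(Y_{2}), \qquad \cC(M) = \cC(\Sigma)/(\fri_{1} + \fri_{2}),
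\end{equation}
where $\fri_{j}$ is the kernel of $\cC(\Sigma) \to \cC(Y_{j})$.

Fix an ideal triangulation of $\Sigma$. It has $N := 6g - 3$ edges. Let $\Gamma \subset \ZZ_{\ge 0}^{N}$ be the monoid of edge weights which have an even sum and satisfy the triangle inequalities in each triangle. It is a normal affine monoid of rank $N$. Each $a \in \Gamma$ is the vector of intersection numbers of a unique multicurve $[a]$ without contractible components. Its \emph{degree} $|a|$ is the sum of the coordinates.

\begin{theorem}[\cite{AF17, FKL19}]\label{thm:leading}
The multicurves $[a]$ form a basis of $\cA$. The product $[a][b]$ is a power of $A$ times $[a+b]$, plus a linear combination of multicurves of smaller degree.
\end{theorem}

Let $a_{1}, \ldots, a_{\ell}$ be nonzero generators of $\Gamma$. The associated graded algebra $\gr \cA$ is generated by the skew commuting elements $[a_{i}]$. Hence $\cA$ is left and right Noetherian, and $\cC(\Sigma)$ is generated by finitely many simple closed curves.

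Let $T_{m}$ be the Chebyshev polynomial with $T_{m}(x + x^{-1}) = x^{m} + x^{-m}$. A polynomial is evaluated at a framed knot by taking parallel copies.

\begin{theorem}[\cite{BW16, Le15}]\label{thm:threading}
Let $\zeta \in \CC$ be a primitive $m$-th root of unity. Replacing each component $\gamma$ of a link by $T_{m}(\gamma)$ defines a linear map $\Fr_{m} : \cC(Y) \otimes \CC \to \cS_{\zeta}(Y)$. Taking the union with $\Fr_{m}(x)$ makes $\cS_{\zeta}(Y)$ a module over $\cC(Y) \otimes \CC$. For a thickened surface, $\Fr_{m}$ is an algebra homomorphism with central image.
\end{theorem}

We denote by $\cS_{\zeta}(M)_{\chi}$ the localization of this module at a character $\chi$.

\begin{theorem}[\cite{FKL25, FFK24}]\label{thm:rankone}
If $\zeta \in \CC$ has odd order and $\chi$ is irreducible, then $\cS_{\zeta}(M)_{\chi}$ is free of rank one over the local ring of $\cC(M) \otimes \CC$ at $\chi$.
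\end{theorem}

For characters of multiplicity one, we only use that the fiber at $\chi$ is one-dimensional, which is the theorem of \cite{FKL25}. We also need an integral form of Theorem \ref{thm:threading}.

\begin{lemma}\label{lem:integral}
There is a ring homomorphism $\Fr_{m} : \cC(\Sigma) \to \cA/\Phi_{m}\cA$ with central image, sending each simple closed curve $\gamma$ to $T_{m}(\gamma)$. It has the following properties.
\begin{enumerate}
\item Every element of $\Fr_{m}(\fri_{j})$ has a lift in $I_{j}$. Hence $\Fr_{m}(\fri_{j})$ annihilates $\cS(Y_{j})/\Phi_{m}$, and $\cS(M)/\Phi_{m}$ is a $\cC(M)$-module.
\item The algebra $\cA/\Phi_{m}\cA$ is a finitely generated $\cC(\Sigma)$-module.
\end{enumerate}
\end{lemma}

\begin{proof}
By freeness, $\cA/\Phi_{m}$ and $\cS(Y_{j})/\Phi_{m}$ embed in their specializations at $\zeta \in \CC$. So the first assertion follows from Theorem \ref{thm:threading}. Since threading commutes with the inclusion of $\Sigma \times [0,1]$ in $Y_{j}$, the image of $\Fr_{m}(\fri_{j})$ in $\cS(Y_{j})/\Phi_{m}$ is zero. Together with centrality and \eqref{eqn:Heegaard}, this proves (1).

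The leading term of $\Fr_{m}([a])$ is $[ma]$. By Theorem \ref{thm:leading} and induction on the degree, $\cA/\Phi_{m}$ is generated over $\cC(\Sigma)[q]/(\Phi_{m})$ by the multicurves $[\sum r_{i}a_{i}]$ with $0 \le r_{i} < m$. This proves (2).
\end{proof}


\section{The Habiro ring of a number field}\label{sec:Habiro}

In this section, we recall the Habiro ring and describe its projective modules. Let $K$ be a number field, let $\Delta$ be an even multiple of its discriminant, and let $R = \cO_{K}[1/\Delta]$. The letter $p$ denotes a prime not dividing $\Delta$. The $p$-adic completion $R_{p}$ is a product of unramified extensions of $\ZZ_{p}$, so it has a unique automorphism $\varphi_{p}$ with $\varphi_{p}(x) \equiv x^{p} \bmod p$. Set
\[
	\Lambda_{m} := \varprojlim_{s} R[q]/(\Phi_{m}^{s}), \qquad \Lambda_{m,p} := \varprojlim_{s} R[q]/(p, \Phi_{m})^{s}.
\]
Modulo $p$, the polynomial $\Phi_{pm}$ is a positive power of $\Phi_{m}$. Hence $\Lambda_{pm,p} = \Lambda_{m,p}$. We let $\varphi_{p}$ act on this ring by fixing $q$.

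\begin{definition}[\cite{GSWZ24, Wag25}]\label{def:Habiro}
The \emph{Habiro ring} $\cH_{R}$ is the ring of families $(h_{m}) \in \prod_{m \text{ odd}}\Lambda_{m}$ such that $\varphi_{p}(h_{pm}) = h_{m}$ in $\Lambda_{m,p}$ for all $m$ and $p$.
\end{definition}

The ring of \cite{GSWZ24} also has components for even $m$. Since $2$ is invertible in $R$, they are not glued to the odd ones. The description by $\Phi_{m}$-adic completions, instead of Taylor series, follows \cite{Wag25}.

The ring $\Lambda_{m}/\Phi_{m} = R[q]/(\Phi_{m})$ is reduced, and it is finite and flat over $\ZZ[1/\Delta]$. The ring $\Lambda_{m}$ is a finite product of regular domains, and all of its maximal ideals have height two. Each factor has a maximal ideal over $p$, and $\Lambda_{m,p}$ is the product of the completions of $\Lambda_{m}$ at the maximal ideals over $p$. In particular, $\Lambda_{m} \to \Lambda_{m,p}$ is flat and injective. For a $\Lambda_{m}$-module $V_{m}$, we write $V_{m,p} := V_{m} \otimes_{\Lambda_{m}} \Lambda_{m,p}$.

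\begin{lemma}\label{lem:density}
In each local factor of $\Lambda_{m,p}$, every $\Phi_{p^{k}m}$ with $k \ge 0$ lies in a prime of height one. Such a prime does not contain $p$, and it determines $k$.
\end{lemma}

\begin{proof}
The element $\Phi_{p^{k}m}$ is nonzero and lies in $(p, \Phi_{m})$, so it lies in a prime of height one. The quotient $\Lambda_{m,p}/\Phi_{p^{k}m} = R_{p}[q]/(\Phi_{p^{k}m})$ has no $p$-torsion, so its minimal primes do not contain $p$. Finally, distinct cyclotomic polynomials are coprime in $\QQ_{p}[q]$.
\end{proof}

\begin{definition}
A \emph{glued module} $V$ of rank $\mu$ consists of finitely generated projective $\Lambda_{m}$-modules $V_{m}$ of rank $\mu$, together with $\varphi_{p}$-semilinear isomorphisms $\theta : V_{pm,p} \to V_{m,p}$ for all $m$ and $p$. A \emph{section} of $V$ is a family $(v_{m}) \in \prod V_{m}$ with $\theta(v_{pm}) = v_{m}$.
\end{definition}

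\begin{proposition}\label{prop:patching}
Taking sections is an equivalence from glued modules of rank $\mu$ to finitely generated projective $\cH_{R}$-modules of rank $\mu$. Its inverse is $\cL \mapsto (\cL \otimes \Lambda_{m})_{m}$.
\end{proposition}

\begin{proof}
A finitely generated projective module $\cL$ is the module of sections of $(\cL \otimes \Lambda_{m})_{m}$, since this holds for free modules. Now let $V$ be a glued module.

\textsf{Step 1.} Finite quotients.

Let $f = \prod \Phi_{n}^{e_{n}}$ be a finite product over odd $n$, and consider the finite free $\ZZ_{p}$-module
\[
	V(f)_{p} := \bigoplus_{p \,\nmid\, m} V_{m,p}/fV_{m,p}.
\]
For $p \nmid m$, the element $\Phi_{n}$ is a unit of $\Lambda_{m,p}$ unless $n = p^{k}m$ for some $k$. So the Chinese remainder theorem and the maps $\theta$ identify $V(f)_{p} \otimes \QQ$ with $\bigoplus_{n}(V_{n}/\Phi_{n}^{e_{n}}) \otimes \QQ_{p}$. If $p$ divides no $n$ with $e_{n} > 0$, this identification holds over $\ZZ_{p}$. Hence there is a unique $\ZZ[1/\Delta]$-lattice $V(f) \subset \bigoplus_{n}(V_{n}/\Phi_{n}^{e_{n}}) \otimes \QQ$ whose completions are the $V(f)_{p}$.

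Applied to $(\Lambda_{m})_{m}$, this construction gives a ring $\cH(f)$, which is finite and flat over $\ZZ[1/\Delta]$. The module $V(f)$ is projective of rank $\mu$ over $\cH(f)$, and $V(f')/fV(f') = V(f)$ when $f \mid f'$. Both statements can be checked after completion at each $p$, where they are clear. We have $V(\Phi_{m}^{e}) = V_{m}/\Phi_{m}^{e}$, and $V_{m,p} = \varprojlim_{f}V_{m,p}/f$ by compactness. Therefore $\varprojlim_{f}V(f)$ is the module of sections of $V$, and $\varprojlim_{f}\cH(f) = \cH_{R}$.

\textsf{Step 2.} Passage to the limit.

Along a cofinal chain of polynomials $f$ starting with $1$, we construct compatible surjections $s : \cH(f)^{2\mu} \to V(f)$ and right inverses $t$. Suppose that they are given for $f$, and let $f \mid f'$. Lift $s$ to a list of $2\mu$ vectors of $V(f')$. They generate $V(f')$ at all primes containing $f$, and we may change them by elements of $fV(f')$.

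The subgroup $fV(f')$ spans, over $\QQ$, the sum of the fibers at the minimal primes not containing $f$. So after a general change, the first $\mu$ vectors are a basis at these minimal primes. Since $\cH(f')$ has dimension one, they are then a basis at all primes not containing $f$, except for finitely many maximal ideals. By the Chinese remainder theorem, we can make the last $\mu$ vectors a basis at those maximal ideals. This gives a surjective lift $s'$.

By projectivity, $t$ has a lift $t'$. The map $s't' - 1$ takes values in $fV(f')$, so it equals $s'u$ for a map $u$ with values in $f\cH(f')^{2\mu}$. Then $t' - u$ is a right inverse of $s'$ which lifts $t$.

In the limit, $e = ts$ is an idempotent matrix over $\cH_{R}$. The module of sections of $V$ is $e\cH_{R}^{2\mu}$, and $V_{m} = e\Lambda_{m}^{2\mu}$, compatibly with the maps $\theta$. The rank of $e$ is $\mu$ because $\cH_{R}$ embeds in $\prod \Lambda_{m}$.
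\end{proof}


\section{Generators}\label{sec:generators}

In this section, we prove Theorem \ref{thm:generatorsintro}. The generators in Lemma \ref{lem:integral} have degree growing with $m$. At isolated characters, we will find a bound which depends neither on $m$ nor on the characteristic.

Let $\kk$ be an algebraically closed field, and let $\xi \in \kk^{\times}$ have odd order $m$. By Lemma \ref{lem:integral}, $\cS_{\xi}(M)$ is a coherent sheaf on $X := \spec (\cC(M) \otimes \kk)$. Let $X_{0}$ be the finite set of isolated points of $X$.

\begin{theorem}\label{thm:generators}
There is a finite set of links in $M$ which spans $\bigoplus_{\chi \in X_{0}}\cS_{\xi}(M)_{\chi}$ for every choice of $\kk$ and $\xi$.
\end{theorem}

Let $\cA_{\xi}$ be the specialization of $\cA$, and let $\cR := \bigoplus_{n \ge 0}\cA_{\xi}^{\le n}t^{n}$ be its Rees algebra for the degree filtration. Let $D$ be the central graded subalgebra generated by $t$ and the elements $\Fr_{m}([a_{i}])t^{m|a_{i}|}$. As in the proof of Lemma \ref{lem:integral}, $\cR$ is a finite $D$-module, so $\dim D = N+1$. A comparison of leading terms shows that $\Fr_{m}$ is injective over $\kk$, so $D[t^{-1}] = (\cC(\Sigma) \otimes \kk)[t^{\pm 1}]$. Let $\fm$ be the graded maximal ideal of $D$, and let $U := \spec D \setminus \{\fm\}$.

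\begin{lemma}\label{lem:vanishing}
For $n \ge 0$, we have $H^{0}(U, \cR)_{n} = \cR_{n}$, and $H^{i}(U, \cR)_{n} = 0$ for all $i > 0$.
\end{lemma}

\begin{proof}
We must show that the local cohomology $H_{\fm}^{*}(\cR)$ vanishes in degrees $n \ge 0$. The local cohomology of $\cR/t\cR = \gr \cA_{\xi}$ is computed by the \v{C}ech complex of the central elements $[ma_{i}]$. This complex is $\ZZ^{N}$-graded. Each localization in it embeds in the localization at all of the $[ma_{i}]$, whose graded pieces have dimension at most one. So in each multidegree, the complex is isomorphic to the corresponding complex for the commutative monoid algebra $\kk[\Gamma]$. Since $\Gamma$ is normal, its cohomology occurs only in multidegrees $-a$ with $a$ in the interior of the cone of $\Gamma$ (\cite[Theorem 6.3.5]{BH98}). Thus $H_{\fm}^{*}(\cR/t\cR)$ vanishes in degrees $n \ge 0$.

By the long exact sequence, $t : H_{\fm}^{i}(\cR)_{n} \to H_{\fm}^{i}(\cR)_{n+1}$ is injective for $n \ge 0$. Every local cohomology class is killed by a power of $t$, so the lemma follows.
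\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generators}]
Resolve $\cS(Y_{1})$ and $\cS(Y_{2})$ by finitely generated free $\cA$-modules, starting with $\cA$ itself. These resolutions stay exact under any specialization, because all modules involved are free over $\ZZ[q^{\pm 1}]$. Take their tensor product over $\cA$, and keep the terms of homological degree at most $N$. Each term is a finite sum of copies of $\cA$. The differentials are given by left and right multiplications by finitely many elements of $\cA$. Let $d$ bound the degrees of these elements. It does not depend on $\kk$ or $\xi$. We claim that the multicurves of degree at most $n := Nd$ have the required property.

Specialize at $\xi$ and multiply the differentials by $t^{d}$. We obtain a complex $C_{\bullet}$ of finite graded $D$-modules, in which $C_{0} = \cR$ and $C_{j}$ is a sum of copies of $\cR(-jd)$. By Lemma \ref{lem:vanishing}, its hypercohomology satisfies
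\begin{equation}\label{eqn:hyper}
	\mathbb{H}^{0}(U, C_{\bullet})_{n} = H_{0}(C_{\bullet})_{n}.
\end{equation}
The right hand side is a quotient of $\cA_{\xi}^{\le n}$.

Let $\cF_{j}$ be the coherent sheaf on $U$ associated to $H_{j}(C_{\bullet})$. For $j < N$, we have
\[
	H_{j}(C_{\bullet})[t^{-1}] = \Tor_{j}^{\cA_{\xi}}(\cS_{\xi}(Y_{1}), \cS_{\xi}(Y_{2}))[t^{\pm 1}],
\]
which is annihilated by $\fri_{1} + \fri_{2}$ by Lemma \ref{lem:integral}. So $\cF_{j}$ is supported on the closed cone $W := \{t = 0\} \cup (X \times \GG_{m})$. The subset $E := X_{0} \times \GG_{m}$ is open in $W$. It is also closed in $U$, because it is a finite union of orbits of the grading torus. Choose a homogeneous $z \in D$ which vanishes on $W \setminus E$ and nowhere on $E$.

Each $\cF_{j}$ with $j < N$ is the direct sum of a sheaf supported on the affine scheme $E$ and a sheaf killed by a power of $z$. Hence a power of $z$ kills $H^{i}(U, \cF_{j})$ for $i > 0$. On the other hand, $z$ acts bijectively on the direct summand
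\[
	G := \bigoplus_{\chi \in X_{0}}\cS_{\xi}(M)_{\chi}[t^{\pm 1}] \subset H^{0}(U, \cF_{0}).
\]

Consider the spectral sequence $H^{i}(U, \cF_{j}) \Rightarrow \mathbb{H}^{i-j}(U, C_{\bullet})$. The differentials starting from $H^{0}(U, \cF_{0})$ are $D$-linear, and they take values in subquotients of $H^{r}(U, \cF_{r-1})$ with $r \ge 2$. These groups are zero for $r > N$, and they are killed by a power of $z$ for $r \le N$. So all of these differentials vanish on $G$, and $G$ lies in the image of $\mathbb{H}^{0}(U, C_{\bullet})$. Taking the part of degree $n$ and using \eqref{eqn:hyper}, we obtain the claim.
\end{proof}

\begin{corollary}\label{cor:nonHaken}
Suppose that $M$ is irreducible and non-Haken. Then the links in Theorem \ref{thm:generators} generate $\cS(M)/f\cS(M)$ for every product $f$ of cyclotomic polynomials of odd index. They also generate $\varprojlim_{f}\cS(M)/f\cS(M)$ over $\varprojlim_{f}\ZZ[q]/(f)$.
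\end{corollary}

\begin{proof}
We first recall why $\cC(M)$ is finite over $\ZZ$. Otherwise, there is a homomorphism from $\cC(M)$ to a discretely valued field under which some knot has negative valuation. After a finite field extension, it is the character of an $\SL_{2}$-representation (see \cite{Luo99} for arbitrary characteristic). Then $\pi_{1}(M)$ acts on the Bruhat-Tits tree without a fixed vertex, and $M$ contains an essential surface (\cite{CS83}). This contradicts the assumption.

Thus $X = X_{0}$ for every $\kk$. By Lemma \ref{lem:integral}, $\cS(M)/f\cS(M)$ is a finitely generated abelian group. By Theorem \ref{thm:generators}, the links generate it modulo every maximal ideal of $\ZZ[q]/(f)$. So they generate it by Nakayama's lemma. For $f \mid f'$, the module of relations among them modulo $f'$ surjects onto the module of relations modulo $f$. Hence they also generate the inverse limit.
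\end{proof}


\section{Completion at a character}\label{sec:completion}

From now on, $\chi$ is an isolated irreducible character of $M$, with multiplicity $\mu$ and trace field $K$. In this section, we complete $\cS(M)$ along $\chi$ and one cyclotomic polynomial. A subscript $R$ denotes the tensor product with $R$ over $\ZZ$.

\begin{definition}\label{def:admissible}
An even multiple $\Delta$ of the discriminant of $K$ is \emph{admissible} if the following conditions hold for $R = \cO_{K}[1/\Delta]$.
\begin{enumerate}
\item The character $\chi$ takes values in $R$.
\item The kernel $\fa$ of $\chi : \cC(M)_{R} \to R$ satisfies $\fa^{c} = \fa^{c+1}$ for some $c \ge 1$.
\item The finite $R$-algebra $B := \cC(M)_{R}/\fa^{c}$ is torsion free.
\end{enumerate}
\end{definition}

These conditions hold with $K$ in place of $R$, because $\chi$ is isolated. Since $\cC(M)$ is a finitely generated ring, they hold for every sufficiently divisible $\Delta$. We fix an admissible $\Delta$. The rank of $B$ is $\mu$. If $\mu = 1$, then $B = R$ and we take $c = 1$.

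Let $\fb$ be the kernel of $\cC(\Sigma)_{R} \to B$. By \eqref{eqn:Heegaard} and the equality $\fa^{c} = \fa^{2c}$, we have
\begin{equation}\label{eqn:transverse}
	\fb = \fb^{2} + (\fri_{1})_{R} + (\fri_{2})_{R}.
\end{equation}
Fix $m$, and extend $\Fr_{m}$ linearly over $R$. Let $J \subset \cA_{R}$ be the preimage of the ideal of $\cA_{R}/\Phi_{m}$ generated by $\Fr_{m}(\fb)$. Let $F^{r}$ be the image of $J^{r}$ in $\cS(M)_{R}$, where $J^{r} = \cA_{R}$ for $r \le 0$.

\begin{lemma}\label{lem:stabilize}
For $s \ge 1$, the module $P_{s} := \cS(M)_{R}/(F^{r} + \Phi_{m}^{s}\cS(M)_{R})$ does not depend on $r \ge 2s - 1$.
\end{lemma}

\begin{proof}
Let $U_{j}$ be the set of elements of $I_{j}$ which are central modulo $\Phi_{m}$. By \eqref{eqn:transverse} and Lemma \ref{lem:integral},
\[
	J \subset J^{2} + U_{1}\cA_{R} + \cA_{R}U_{2} + \Phi_{m}\cA_{R}.
\]
Let $r \ge 1$, and multiply this inclusion by $J^{r-1}$ on the right. The term $U_{1}J^{r-1}$ lies in the right ideal $(I_{1})_{R}$. For $u \in U_{2}$, the Leibniz rule gives $[u, J^{r-1}] \subset \Phi_{m}J^{r-2}$. So the term $\cA_{R}U_{2}J^{r-1}$ lies in $(I_{2})_{R} + \Phi_{m}J^{r-2}$. Passing to $\cS(M)_{R}$, we obtain
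\[
	F^{r} \subset F^{r+1} + \Phi_{m}F^{r-2}.
\]
By iteration, $F^{r} \subset F^{r'} + \Phi_{m}F^{r-2}$ for all $r' \ge r$. Induction on $s$ now gives $F^{2s-1} \subset F^{r'} + \Phi_{m}^{s}\cS(M)_{R}$ for all $r' \ge 2s-1$.
\end{proof}

\begin{definition}
The \emph{completed skein module} is the $\Lambda_{m}$-module $\hS_{m} := \varprojlim_{s}P_{s}$.
\end{definition}

\begin{proposition}\label{prop:coherent}
The module $\hS_{m}$ is generated over $\Lambda_{m}$ by finitely many links, and $\hS_{m}/\Phi_{m}^{s} = P_{s}$. For any $\sigma : R[q]/(\Phi_{m}) \to \CC$, we have
\[
	\hS_{m} \otimes_{\sigma} \CC = \cS_{\sigma(q)}(M)_{\sigma\chi},
\]
and this space has dimension $\mu$.
\end{proposition}

\begin{proof}
Lemma \ref{lem:stabilize} gives $P_{s+1}/\Phi_{m}^{s} = P_{s}$. It follows that $\hS_{m}$ is $\Phi_{m}$-adically complete and that $\hS_{m}/\Phi_{m}^{s} = P_{s}$ (\cite[Tag 09B8]{Sta}). We have
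\[
	P_{1} = (\cS(M)_{R}/\Phi_{m}) \otimes_{\cC(M)_{R}} B,
\]
which is a finite $R$-module by Lemma \ref{lem:integral}. By completeness, any links which generate $P_{1}$ also generate $\hS_{m}$.

Under $\sigma$, the ideal $\fa$ becomes the maximal ideal of $\sigma\chi$. The ideal $\fa^{c}$ is generated by an idempotent, so $B \otimes_{\sigma} \CC$ is the local ring at $\sigma\chi$, and $P_{1} \otimes_{\sigma}\CC$ is the stated localization. A Galois conjugate of an irreducible character is irreducible. So the dimension is $\mu$ by Theorem \ref{thm:rankone}.
\end{proof}


\section{Relations between roots of unity}\label{sec:relations}

In this section, we compare the modules $\hS_{m}$ for different $m$, and we use the comparison to compute their rank.

\begin{proposition}\label{prop:gluing}
For every $p \nmid \Delta$, there is a $\varphi_{p}$-semilinear isomorphism $\theta : \hS_{pm,p} \to \hS_{m,p}$ which sends the class of each link to the class of the same link.
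\end{proposition}

\begin{proof}
For odd $n$ and a homomorphism $\psi : \cC(\Sigma) \to R_{p}$, let $\fJ(n, \psi)$ be the two-sided ideal of $\cA \otimes R_{p}$ generated by $p$, $\Phi_{n}$, and the elements $T_{n}(\gamma) - \psi(\gamma)$ for all simple closed curves $\gamma$. Let $Q(n, \psi)$ be the completion of $\cS(M) \otimes R_{p}$ with respect to the images of the powers of $\fJ(n, \psi)$.

\textsf{Step 1.} We have $\hS_{m,p} = Q(m, \chi)$.

Let $J' \subset \cA_{R}$ be the ideal generated by $\Phi_{m}$ and the elements $T_{m}(\gamma) - \chi(\gamma)$. Then $(J')^{c} \subset J \subset J'$. By Proposition \ref{prop:coherent}, $\hS_{m,p}$ is the inverse limit of the modules
\[
	P_{s}/p^{s} = \cS(M)_{R}/\left(F^{2s} + (p^{s}, \Phi_{m}^{s})\cS(M)_{R}\right).
\]
The ideals $J^{2s} + (p^{s}, \Phi_{m}^{s})$ are cofinal with the powers of $J' + (p)$. Since $R/p^{s} = R_{p}/p^{s}$, the claim follows.

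\textsf{Step 2.} We have $Q(m, \chi) = Q(pm, \varphi_{p}\chi)$.

We use $T_{pm} = T_{p} \circ T_{m}$ and $T_{p}(x) \equiv x^{p} \bmod p$. They give
\begin{equation}\label{eqn:congruence}
	T_{pm}(\gamma) - \varphi_{p}\chi(\gamma) \equiv \left(T_{m}(\gamma) - \chi(\gamma)\right)^{p} \mod p.
\end{equation}
Also, $\Phi_{pm}$ is congruent to a positive power of $\Phi_{m}$. Hence $\fJ(pm, \varphi_{p}\chi) \subset \fJ(m, \chi)$.

Conversely, $\Phi_{m}$ is central and nilpotent modulo $\fJ(pm, \varphi_{p}\chi)$. Modulo $p$ and $\Phi_{m}$, the ideal $\fJ(m, \chi)$ is generated by the central elements $T_{m}(\gamma) - \chi(\gamma)$, where $\gamma$ runs over a finite set of curves generating $\cC(\Sigma)$. By \eqref{eqn:congruence}, these elements are nilpotent modulo $\fJ(pm, \varphi_{p}\chi)$. So a power of $\fJ(m, \chi)$ lies in $\fJ(pm, \varphi_{p}\chi)$, and the two ideals define the same topology.

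Finally, the automorphism $1 \otimes \varphi_{p}$ of $\cA \otimes R_{p}$ carries $\fJ(pm, \chi)$ onto $\fJ(pm, \varphi_{p}\chi)$. It induces the required map
\[
	\hS_{pm,p} = Q(pm, \chi) \longrightarrow Q(pm, \varphi_{p}\chi) = Q(m, \chi) = \hS_{m,p}. \qedhere
\]
\end{proof}

\begin{proposition}\label{prop:rank}
The module $\hS_{m}$ has generic rank $\mu$ on every component of $\spec \Lambda_{m}$. It is free at each prime of height one containing $\Phi_{m}$.
\end{proposition}

\begin{proof}
Fix a component of $\spec \Lambda_{m}$ and a prime $p \nmid \Delta$. Choose a local factor $\Lambda$ of $\Lambda_{m,p}$ over this component. By flatness, it is enough to compute the generic rank of the finitely generated $\Lambda$-module $V := \hS_{m} \otimes \Lambda$.

Let $\mathfrak{p}_{k}$ be a prime of height one in $\Lambda$ which contains $\Phi_{p^{k}m}$. By Lemma \ref{lem:density}, the $\mathfrak{p}_{k}$ are distinct, and their residue fields have characteristic zero. Apply Proposition \ref{prop:gluing} $k$ times. It identifies the fiber of $V$ at $\mathfrak{p}_{k}$ with a scalar extension of the fiber of $\hS_{p^{k}m}$ at a generic point of $\spec R[q]/(\Phi_{p^{k}m})$. By Proposition \ref{prop:coherent}, this fiber has dimension $\mu$. A finitely generated module over a Noetherian domain is free at all but finitely many primes of height one. So the generic rank of $V$ is $\mu$.

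At a prime of height one containing $\Phi_{m}$, the fiber of $\hS_{m}$ also has dimension $\mu$. Since this equals the generic rank, $\hS_{m}$ is free there.
\end{proof}


\section{The unified bracket}\label{sec:main}

We can now prove the main theorem and its corollaries.

\begin{theorem}\label{thm:main}
Let $\chi$ be an isolated irreducible character of $M$ of multiplicity $\mu$, and let $\Delta$ be admissible. There are a finitely generated projective $\cH_{R}$-module $\cL$ of rank $\mu$ and a $\ZZ[q^{\pm 1}]$-linear map $Z : \cS(M) \to \cL$ such that, for every odd $m$:
\begin{enumerate}
\item for every $\sigma : R[q]/(\Phi_{m}) \to \CC$, the map $\cS_{\sigma(q)}(M) \to \cL \otimes_{\sigma}\CC$ induced by $Z$ factors through an isomorphism $\cS_{\sigma(q)}(M)_{\sigma\chi} \cong \cL \otimes_{\sigma}\CC$;
\item the image of $Z$ generates $\cL \otimes \Lambda_{m}$ outside finitely many maximal ideals.
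\end{enumerate}
The pair $(\cL, Z)$ is unique up to a unique isomorphism.
\end{theorem}

\begin{proof}
\textsf{Step 1.} Existence.

Let $\cL_{m}$ be the double dual of the $\Lambda_{m}$-module $\hS_{m}$. A finitely generated reflexive module over a regular ring of dimension two is projective. By Proposition \ref{prop:rank}, $\cL_{m}$ has rank $\mu$. Double duals commute with the flat extension $\Lambda_{m} \to \Lambda_{m,p}$, so Proposition \ref{prop:gluing} makes $(\cL_{m})_{m}$ a glued module. Let $\cL$ be its module of sections. By Proposition \ref{prop:patching}, $\cL$ is projective of rank $\mu$, and $\cL \otimes \Lambda_{m} = \cL_{m}$. The maps $\theta$ fix the classes of links, so each $x \in \cS(M)$ defines a section $Z(x)$.

The natural map $\hS_{m} \to \cL_{m}$ is an isomorphism wherever $\hS_{m}$ is free. Thus (1) follows from Propositions \ref{prop:coherent} and \ref{prop:rank}. The same map is surjective at every prime of height at most one, because the local ring there is a field or a discrete valuation ring. This gives (2).

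\textsf{Step 2.} Uniqueness.

Let $(\cL', Z')$ be another such pair, and set $\cL'_{m} = \cL' \otimes \Lambda_{m}$. For $x_{0}, \ldots, x_{\mu} \in \cS(M)$, consider
\[
	w := \bigwedge_{i=0}^{\mu}\left(Z(x_{i}), Z'(x_{i})\right) \in \bigwedge\nolimits^{\mu+1}(\cL \oplus \cL').
\]
By (1), $w$ vanishes under every $\sigma$. Since $R[q]/(\Phi_{n})$ is reduced and torsion free, the component $w_{n}$ is divisible by $\Phi_{n}$ for every odd $n$. By the gluing condition, the image of $w_{m}$ over $\Lambda_{m,p}$ is divisible by every $\Phi_{p^{k}m}$. Lemma \ref{lem:density} implies that it is zero, so $w_{m} = 0$.

It follows that the submodule $G_{m} \subset \cL_{m} \oplus \cL'_{m}$ generated by the pairs $(Z(x), Z'(x))$ has generic rank at most $\mu$. By (2), both projections from $G_{m}$ are surjective outside finitely many primes of height two. As $G_{m}$ is torsion free, they are also injective. So they identify both $\cL_{m}$ and $\cL'_{m}$ with the double dual of $G_{m}$.

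We obtain isomorphisms $\cL_{m} \cong \cL'_{m}$ carrying $Z$ to $Z'$. By (2), a linear or semilinear map from $\cL_{m}$ or $\cL_{m,p}$ to a projective module is determined by its values on the image of $Z$. Hence these isomorphisms are unique, and they commute with the gluing maps. Proposition \ref{prop:patching} completes the proof.
\end{proof}

The conditions (1) and (2) do not mention $\Sigma$. So $(\cL, Z)$ is independent of the Heegaard splitting.

\begin{proof}[Proof of Corollary \ref{cor:padic}]
Since $\mu = 1$, we have $\hS_{1}/(q-1) = B = R$, which is generated by the empty link. So $\hS_{1}$ is a cyclic module over the domain $\Lambda_{1} = R[[q-1]]$. It has generic rank one by Proposition \ref{prop:rank}, so it is free with basis $\emptyset$. Thus $\cL_{1} = \hS_{1}$, and the equation $Z(L) = \langle L \rangle Z(\emptyset)$ in $\cL_{1}$ defines $\langle L \rangle$. Its constant term is $\chi(L)$.

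Let $n = p^{k}$. The isomorphism $\theta^{k} : \cL_{n,p} \to \cL_{1,p}$ is $\varphi_{p}^{k}$-semilinear and fixes the classes of links. Therefore $Z(\emptyset)$ is a basis of $\cL_{n,p}$, and $Z(L) = \varphi_{p}^{-k}(\langle L \rangle)Z(\emptyset)$ there. Every component of $\spec R[q]/(\Phi_{n})$ has a point over $p$, so $Z(\emptyset)$ is nonzero at every generic point. By Theorem \ref{thm:main} (1), the geometric bracket of the empty link is nonzero, and $\langle L \rangle_{n}$ is the reduction of $Z(L)/Z(\emptyset)$ modulo $\Phi_{n}$. The formula follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dimension}]
For each isolated irreducible character $\chi$, extend $\hS_{1}$ along $R[[q-1]] \subset \CC[[q-1]]$. By Proposition \ref{prop:rank}, we obtain a free $\CC[[q-1]]$-module $V_{\chi}$ whose rank is the multiplicity of $\chi$. Modulo $q - 1$, the map
\[
	\cS(M) \otimes \CC[[q-1]] \to \bigoplus_{\chi}V_{\chi}
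\]
is the projection of $\cC(M) \otimes \CC$ onto its local factors at these characters. So it is surjective by Nakayama's lemma. Inverting $q - 1$ gives the inequality. If $M$ is hyperbolic, the character of a lift of the holonomy has $[K : \QQ]$ distinct Galois conjugates, all of which are isolated and irreducible.
\end{proof}

We close by explaining why the Taylor expansions of $Z$ should be regarded as perturbation theory around $\chi$. The Wilson loops concentrate at their classical values, at the same rate as the moments of a Gaussian integral.

\begin{proposition}\label{prop:Gaussian}
Suppose that $\mu = 1$. Let $\gamma_{1} \cup \cdots \cup \gamma_{r} \cup L$ be a framed link in $M$, where the $\gamma_{i}$ are knots. Extend $Z$ to an $R$-linear map $\cS(M)_{R} \to \cL_{m}$. Then
\[
	Z\Big(\big(T_{m}(\gamma_{1}) - \chi(\gamma_{1})\big) \cup \cdots \cup \big(T_{m}(\gamma_{r}) - \chi(\gamma_{r})\big) \cup L\Big) \in \Phi_{m}^{\lceil r/2 \rceil}\cL_{m}.
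\]
\end{proposition}

\begin{proof}
Choose a Heegaard splitting in which the link is part of a spine of $Y_{1}$. Then the link can be pushed onto $\Sigma$ so that its framing is the surface framing. By the uniqueness in Theorem \ref{thm:main}, we may compute $Z$ with this splitting. Since $c = 1$, the skein in the statement lies in $F^{r}$. By Lemma \ref{lem:stabilize}, it vanishes in $P_{s} = \hS_{m}/\Phi_{m}^{s}$ for $s = \lceil r/2 \rceil$.
\end{proof}

\begin{thebibliography}{ACDHM21}

\bibitem[AF17]{AF17}
N. Abdiel and C. Frohman.
\newblock The localized skein algebra is Frobenius.
\newblock {\em Algebr. Geom. Topol.} 17 (2017), 3341--3373.

\bibitem[ACDHM21]{ACDHM21}
F. Azad, Z. Chen, M. Dreyer, R. Horowitz, and H.-B. Moon.
\newblock Presentations of the Roger-Yang generalized skein algebra.
\newblock {\em Algebr. Geom. Topol.} 21 (2021). arXiv:2007.11160.

\bibitem[BLP26]{BLP26}
R. P. Bakshi, T. T. Q. L\^e, and J. H. Przytycki.
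\newblock Kauffman bracket skein module of the connected sum of two solid tori.
\newblock arXiv:2604.09971.

\bibitem[BW16]{BW16}
F. Bonahon and H. Wong.
\newblock Representations of the Kauffman bracket skein algebra I: invariants and miraculous cancellations.
\newblock {\em Invent. Math.} 204 (2016), 195--243.

\bibitem[BH98]{BH98}
W. Bruns and J. Herzog.
\newblock {\em Cohen-Macaulay rings.} Revised edition.
\newblock Cambridge University Press, Cambridge, 1998.

\bibitem[Bul97]{Bul97}
D. Bullock.
\newblock Rings of $\SL_{2}(\CC)$-characters and the Kauffman bracket skein module.
\newblock {\em Comment. Math. Helv.} 72 (1997), 521--542.

\bibitem[Che24]{Che24}
H. Chen.
\newblock On the structure of Kauffman bracket skein algebra of a surface.
\newblock arXiv:2406.02299.

\bibitem[CS83]{CS83}
M. Culler and P. B. Shalen.
\newblock Varieties of group representations and splittings of 3-manifolds.
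\newblock {\em Ann. of Math.} 117 (1983), 109--146.

\bibitem[DKS25]{DKS25}
R. Detcherry, E. Kalfagianni, and A. S. Sikora.
\newblock Kauffman bracket skein modules of small 3-manifolds.
\newblock {\em Adv. Math.} 467 (2025).

\bibitem[DG18]{DG18}
T. Dimofte and S. Garoufalidis.
\newblock Quantum modularity and complex Chern-Simons theory.
\newblock {\em Commun. Number Theory Phys.} 12 (2018), 1--52.

\bibitem[FFK24]{FFK24}
M. Farajzadeh-Tehrani, C. Frohman, and J. Kania-Bartoszy\'nska.
\newblock The Kauffman bracket skein module at an irreducible representation.
\newblock Preprint, 2024.

\bibitem[FKL19]{FKL19}
C. Frohman, J. Kania-Bartoszy\'nska, and T. T. Q. L\^e.
\newblock Unicity for representations of the Kauffman bracket skein algebra.
\newblock {\em Invent. Math.} 215 (2019), 609--650.

\bibitem[FKL25]{FKL25}
C. Frohman, J. Kania-Bartoszy\'nska, and T. T. Q. L\^e.
\newblock Sliced skein algebras and geometric Kauffman bracket.
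\newblock {\em Adv. Math.} 463 (2025).

\bibitem[GL23]{GL23}
S. Garoufalidis and T. T. Q. L\^e.
\newblock From 3-dimensional skein theory to functions near $\QQ$.
\newblock Preprint, 2023.

\bibitem[GSWZ24]{GSWZ24}
S. Garoufalidis, P. Scholze, C. Wheeler, and D. Zagier.
\newblock The Habiro ring of a number field.
\newblock arXiv:2412.04241.

\bibitem[GSW23]{GSW23}
S. Garoufalidis, M. Storzer, and C. Wheeler.
\newblock Perturbative invariants of cusped hyperbolic 3-manifolds.
\newblock Preprint, 2023.

\bibitem[GY24]{GY24}
S. Garoufalidis and T. Yu.
\newblock A quantum trace map for 3-manifolds.
\newblock Preprint, 2024.

\bibitem[GJS23]{GJS23}
S. Gunningham, D. Jordan, and P. Safronov.
\newblock The finiteness conjecture for skein modules.
\newblock {\em Invent. Math.} 232 (2023), 301--363.

\bibitem[GS23]{GS23}
S. Gunningham and P. Safronov.
\newblock Deformation quantization and perverse sheaves.
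\newblock Preprint, 2023.

\bibitem[Hab08]{Hab08}
K. Habiro.
\newblock A unified Witten-Reshetikhin-Turaev invariant for integral homology spheres.
\newblock {\em Invent. Math.} 171 (2008), 1--81.

\bibitem[Hid86]{Hid86}
H. Hida.
\newblock Iwasawa modules attached to congruences of cusp forms.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup.} 19 (1986), 231--273.

\bibitem[Law95]{Law95}
R. Lawrence.
\newblock Asymptotic expansions of Witten-Reshetikhin-Turaev invariants for some simple 3-manifolds.
\newblock {\em J. Math. Phys.} 36 (1995), 6106--6129.

\bibitem[L\^e15]{Le15}
T. T. Q. L\^e.
\newblock On Kauffman bracket skein modules at roots of unity.
\newblock {\em Algebr. Geom. Topol.} 15 (2015), 1093--1117.

\bibitem[Luo99]{Luo99}
F. Luo.
\newblock Characters of $\SL(2)$ representations of groups.
\newblock {\em J. Differential Geom.} 53 (1999), 575--626.

\bibitem[Oht96]{Oht96}
T. Ohtsuki.
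\newblock A polynomial invariant of rational homology 3-spheres.
\newblock {\em Invent. Math.} 123 (1996), 241--257.

\bibitem[PP24]{PP24}
S. Panitch and S. Park.
\newblock 3d quantum trace map.
\newblock Preprint, 2024.

\bibitem[Prz99]{Prz99}
J. H. Przytycki.
\newblock Fundamentals of Kauffman bracket skein modules.
\newblock {\em Kobe J. Math.} 16 (1999), 45--66.

\bibitem[PS00]{PS00}
J. H. Przytycki and A. S. Sikora.
\newblock On skein algebras and $\SL_{2}(\CC)$-character varieties.
\newblock {\em Topology} 39 (2000), 115--148.

\bibitem[Roz98]{Roz98}
L. Rozansky.
\newblock On $p$-adic properties of the Witten-Reshetikhin-Turaev invariant.
\newblock Preprint, 1998.

\bibitem[Sik12]{Sik12}
A. S. Sikora.
\newblock Character varieties.
\newblock {\em Trans. Amer. Math. Soc.} 364 (2012), 5173--5208.

\bibitem[Sta]{Sta}
The Stacks Project Authors.
\newblock {\em The Stacks project.}

\bibitem[Wag25]{Wag25}
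F. Wagner.
\newblock $q$-Hodge complexes over the Habiro ring.
\newblock Preprint, 2025.

\bibitem[Wei62]{Wei62}
A. Weil.
\newblock On discrete subgroups of Lie groups II.
\newblock {\em Ann. of Math.} 75 (1962), 578--602.

\bibitem[Whe23]{Whe23}
C. Wheeler.
\newblock Quantum modularity for a closed hyperbolic three-manifold.
\newblock Preprint, 2023.

\end{thebibliography}

\end{document}
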